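\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label=(\alph*)}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Ocal}{\mathcal{O}}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
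\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Ima}{Im}

\title[The optimal torsion bound via theta Wronskians]{The optimal torsion bound for degenerating abelian varieties via theta Wronskians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the optimal exponent in the geometric torsion conjecture for abelian varieties with a totally degenerate fibre. Over the function field of a curve of genus $\gamma$ in characteristic zero, such an abelian variety of dimension $g$ has at most $c(g)(\gamma+1)^{2g/3}$ rational torsion points. More generally, we prove a sharp bound for every toric rank. As an application, a non-complete curve in a Siegel modular variety of level $n$ has genus at least of order $n^3$.
\end{abstract}

\maketitle

\section{Introduction}

The torsion conjecture predicts that the number of rational torsion points on an abelian variety is bounded in terms of the dimension and the ground field. Its geometric form concerns the function field $K$ of a smooth projective geometrically connected curve $B$ of genus $\gamma$ over a field of characteristic zero. For non-isotrivial elliptic curves, the answer can be read off from the genera of the modular curves: there are $O((\gamma+1)^{2/3})$ rational torsion points, and the universal elliptic curves over the curves $X(n)$ attain this order of growth.

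In higher dimension one has to control all curves in a moduli space. Full level structures have been bounded by Nadel for $\gamma\leq 1$ \cite{nadel} and by Hwang--To in general \cite{HT}. Bakker--Tsimerman proved the conjecture for abelian varieties with real multiplication \cite{BT}, and the general case has recently been settled by Looper--Yap, with inexplicit bounds \cite{LY}. Gao--Gu gave explicit bounds, which are polynomial in the genus if no factor has good reduction everywhere \cite{GG}. Huang treated the remaining case and obtained the following result \cite[Cor.~1.1.2]{huang}:

\begin{thm*}[Gao--Gu, Huang, 2026]
An abelian variety $A/K$ of dimension $g$ with trivial trace satisfies
\[
\#A(K)_{\mathrm{tors}}\leq c(g)(\gamma+1)^{16g}.
\]
\end{thm*}

This leaves the problem of finding the true exponent. Powers of the universal elliptic curve show that it is at least $2g/3$. Already for $g=1$, this value cannot be reached by measuring embedded discs or horoballs: in the modular curve of level $n$ they have area $O(n^2)$, while the genus has order $n^3$.

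In this work, we solve the problem for abelian varieties with a totally degenerate fibre. Let us define the \emph{toric rank} of $A$ at a place as the dimension of the toric part of the reduction, after a finite extension over which $A$ becomes semistable. Our main result bounds the part of the torsion that such a place can detect:

\begin{thm*}\footnote{See Theorem \ref{thm_genus}, and Theorem \ref{thm_height} for the corresponding bound in terms of the height.}
Let $A/K$ be an abelian variety of dimension $g$ which has toric rank $r$ at some place. Let $T\cong\bigoplus_{i=1}^{2g}\ZZ/n_i\ZZ$, with $n_1\mid\dots\mid n_{2g}$, be a finite subgroup of $A(K)$. Then
\[
n_1n_2\cdots n_{2r}\leq c(g)(\gamma+1)^{2r/3}
\]
with an effective constant $c(g)$. The exponent is optimal for all $1\leq r\leq g$.
\end{thm*}

There is no hypothesis on the polarization, on the endomorphisms, or on the reduction at the other places. The two most interesting cases are the following:

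\begin{cor*}\leavevmode
\begin{enumerate}
\item If $A$ has toric rank $g$ at some place, then
\[
\#A(K)_{\mathrm{tors}}\leq c(g)(\gamma+1)^{2g/3}.
\]
\item If $A$ has positive toric rank at some place and $A[n]\subseteq A(K)$, then $n^3\leq c(g)(\gamma+1)$.
\end{enumerate}
\end{cor*}

Part (b) applies to the normalization of any closed non-complete curve in a Siegel modular variety of level $n\geq 3$. Let us stress that we do not determine the optimal exponent for $\#A(K)_{\mathrm{tors}}$ in the absence of a totally degenerate fibre. In particular, our theorem says nothing about families with potentially good reduction everywhere.

The proof studies the Wronskian formed by the Taylor coefficients of a basis of theta functions. The curvature of the Hodge bundle bounds the number of its zeros in terms of the height of $A$, and a degenerate fibre forces a zero of high order. In order to bring in a torsion point of order $n$ which specializes into the torus, we glue $A$ to a constant copy of $\Gm$ along $\ZZ/n\ZZ$. Since the exponents in a theta series are quadratic in the frequency, this improves the estimate by a factor $n^2$. For a full level structure, the width of the cusp supplies the third factor $n$.

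The combination of a degree inequality with a multiplicity estimate comes from transcendence theory, see Masser--W\"ustholz \cite{MW}, Bost \cite{bost} and Gaudron--R\'emond \cite{GR}. Theta functions have been used to bound torsion over number fields by David \cite{david}. The multiplicity estimate that we need is due to Philippon and Nakamaye \cite{philippon,nakamaye}. As a byproduct, we bound the number of fibres containing an abelian subvariety of small degree, uniformly in the polarization (Proposition \ref{prop_special}).

Each finite collection of data over a field of characteristic zero descends to a subfield that embeds into $\CC$. We will therefore work over $\CC$. The symbol $c(g)$ denotes an effective constant which may change from line to line.

\section{The size of a polarized abelian variety}

In this section we introduce an invariant of polarized abelian varieties and show that it controls the order of vanishing of theta functions.

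\subsection{Lattices and polarizations}
Let $A=V_\RR/L$ be a complex abelian variety of dimension $g$, where $V=L\otimes\QQ$. By a \emph{polarization} we mean a rational Riemann form $E$ on $V$. It defines a Euclidean metric on $V_\RR$. If $Y$ is an abelian subvariety of $A$, or the quotient of $A$ by an abelian subvariety, let us write $\chi(Y)$ for the covolume of $H_1(Y,\ZZ)$ in the induced metric. We have $\chi(0)=1$ and $\chi(A)=\chi(Y)\chi(A/Y)$. For a subvariety, $\chi(Y)$ is the absolute value of the Pfaffian of $E$ on $H_1(Y,\ZZ)$. If $E$ is the class of a line bundle $M$, then
\[
h^0(Y,M)=\chi(Y),\qquad \deg_MY=(\dim Y)!\,\chi(Y).
\]

\begin{defin}
The \emph{size} of $Y\neq0$ is $\rho(Y):=\chi(Y)^{1/\dim Y}$. Let $\rho_{\min}(A)$ be the smallest size of a non-zero abelian subvariety and $\rho_{\max}(A)$ the largest size of a non-zero quotient. We call $A$ \emph{balanced} if $\rho_{\min}(A)=\rho(A)$, or equivalently if $\rho_{\max}(A)=\rho(A)$.
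\end{defin}

We will use the same form $E$ for all lattices in $V$. In particular, $A^\vee=V_\RR/L^\vee$, where $L^\vee$ is the dual lattice with respect to $E$. For a finite subgroup $T\subseteq A$ we have
\begin{equation}\label{eq_sizes}
\rho(A^\vee)=\frac1{\rho(A)},\qquad \rho_{\max}(A^\vee)=\frac1{\rho_{\min}(A)},\qquad \rho(A/T)=\frac{\rho(A)}{|T|^{1/g}}.
\end{equation}
Replacing $E$ by $DE$ multiplies the sizes of $A$ and of its subvarieties and quotients by $D$.

\begin{lem}\label{lem_size}\leavevmode
\begin{enumerate}
\item Let $f\colon A'\to A$ be a non-zero homomorphism of polarized abelian varieties whose operator norm on $H_1(\cdot,\RR)$ is at most $2$. Then $\rho_{\min}(A)\leq4\rho_{\max}(A')$.
\item If a polarized abelian variety over $K$ is $K$-simple, then its very general fibre is balanced.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The isogeny from $A'/(\ker f)^0$ to $Y=f(A')$ has norm at most $2$. Hence $\chi(Y)\leq4^{\dim Y}\chi(A'/(\ker f)^0)$.

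(b) Two abelian subvarieties of a fibre satisfy
\[
\chi(Y_1+Y_2)\,\chi((Y_1\cap Y_2)^0)\leq\chi(Y_1)\chi(Y_2),
\]
by the corresponding inequality for Euclidean lattices \cite{stuhler}. Thus, the sum of two subvarieties of size $\rho_{\min}$ has size $\rho_{\min}$, and there is a largest subvariety of this size. Monodromy permutes the abelian subvarieties of a very general fibre and preserves their sizes. So the largest one comes from an abelian subvariety over $K$, and it must be the whole fibre.
\end{proof}

\subsection{A multiplicity estimate}
The following result is a form of the multiplicity estimates in \cite{philippon,nakamaye}. It is important for us that no constant depends on the line bundle, so let us give the argument.

\begin{prop}\label{prop_mult}
Let $G$ be a connected commutative algebraic group of dimension $d$, let $\overline G$ be a smooth projective equivariant compactification, and let $M$ be an ample line bundle on $\overline G$. If a non-zero section $s$ of $M$ vanishes to order $m\geq1$ at the origin, then there is a connected algebraic subgroup $H$ of codimension $e\geq1$ with
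\[
(m/d)^e\deg_M\overline H\leq\deg_M\overline G.
\]
\end{prop}

\begin{proof}
Put $S=\lfloor(m-1)/d\rfloor$, so that $S+1\geq m/d$. For $0\leq j\leq d$ let $X_j\subseteq G$ be the locus where $s$ has order at least $jS+1$. These sets decrease, contain the origin and have dimension at most $d-1$. Hence $\dim X_j=\dim X_{j+1}$ for some $j$. Let $Z$ be a component of $X_{j+1}$ of this dimension and let $H$ be the identity component of its stabilizer. Its codimension $e$ is positive.

Let $a\colon\overline G\times G\to\overline G$ be the action and $\Inf^i_0G$ the $i$-th infinitesimal neighbourhood of the origin. The vector bundle
\[
\Jcal:=(\mathrm{pr}_{\overline G})_*\Big(a^*M\big|_{\overline G\times\Inf^{jS}_0G}\Big)
\]
is an iterated extension of copies of $M$. (For an elliptic curve, $\Jcal\otimes M^{-1}$ is the unipotent bundle obtained from the Poincar\'e bundle in \cite[\S4.1]{sprang}.) The section $s$ induces a section of $\Jcal$. Let $I_0$ be the ideal of its zero scheme. On $G$, it is locally generated by the derivatives of $s$ of order at most $jS$.

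Let $I$ be the sum of the pullbacks of $I_0$ under the translations by points of $Z$. Its zero set in $G$ is $\{x: x+Z\subseteq X_j\}$. Each such $x$ maps $Z$ onto a component of $X_j$, so this set is a finite union of cosets of $H$. Since $H+Z\subseteq X_{j+1}$, all sections of $I$ vanish to order at least $S+1$ along $H$.

Finitely many translates suffice to generate $I$. Thus, for every $p\geq1$, the sheaf $I^p\otimes M^p$ is a quotient of an iterated extension of numerically trivial line bundles. By Kodaira vanishing and Castelnuovo--Mumford regularity, there is a $p_0$ such that, for all $l\geq p_0$, every line bundle numerically equivalent to $M^l$ is globally generated and has vanishing $H^1$. It follows that $I^p\otimes M^{p+p_0}$ is globally generated. The intersection of the divisors of $e$ general sections has $\overline H$ as a component, with multiplicity at least $(p(S+1))^e$. All other contributions to the intersection class have non-negative degree \cite[\S\S12.2, 12.4]{fulton}. Therefore
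\[
(p(S+1))^e\deg_M\overline H\leq(p+p_0)^e\deg_M\overline G,
\]
and we conclude by letting $p$ tend to infinity.
\end{proof}

\begin{cor}\label{cor_mult}
Let $A$ be balanced with respect to an ample line bundle $M$. Then a non-zero section of $M$ has order at most $g^2\rho(A)$ at the origin.
\end{cor}

\begin{proof}
The proposition gives $(m/g)^e\leq g^e\chi(A/H)\leq g^e\rho(A)^e$.
\end{proof}

\section{The Wronskian of the theta bundle}

The purpose of this section is to construct the Wronskian and to bound the number of its zeros. We start by recalling the classical theory of theta functions and their degenerations, for which we refer to \cite[Ch.~3, 8]{BL} and \cite[Ch.~II, III]{FC}.

\subsection{Semistable families}\label{sec_families}
Let $C$ be a smooth projective curve and $A$ a polarized semistable abelian variety over $\CC(C)$. It extends to an abelian scheme $\pi\colon A\to C^\circ$ over the locus of good reduction. We call the points of $C\setminus C^\circ$ \emph{cusps}. From now on, $L$ and $V$ are local systems on $C^\circ$.

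Let $\Omega$ be the cotangent bundle along the zero section of the semi-abelian model, and put $\omega=\det\Omega$ and $h=\deg\omega$. On $C^\circ$, the Hodge metric on $\Omega$ has semipositive curvature $\Theta_\Omega$ \cite{griffiths}. Its trace is the curvature $\Theta_\omega$ of $\omega$, so
\begin{equation}\label{eq_curv}
0\leq\Theta_\Omega\leq\Theta_\omega\cdot\mathrm{id}.
\end{equation}
The height $h$ is non-negative, invariant under isogenies and additive in exact sequences.

The local monodromy at a cusp is $1+N$ with $N^2=0$. The space $W:=NV$ of vanishing cycles is isotropic, its dimension is the toric rank, and $\ker N=W^\perp$. The form $E(x,Ny)$ is symmetric and semidefinite with kernel $W^\perp$. Thus
\[
q(Nx):=|E(x,Nx)|
\]
defines a positive definite quadratic form on $W$. For $0\neq w\in W$, the number $\rho(A)/q(w)$ does not change if we replace $E$ by a positive multiple.

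\subsection{The theta bundle}
Let us assume that $E$ takes even integral values on $L$. Let $M$ be the pullback of the Poincar\'e bundle along the graph of the polarization $E/2$. It is rigidified along the zero section and has class $E$ and trivial semicharacter. The \emph{theta bundle} $\Ecal:=\pi_*M$ has rank $\chi=\chi(A)$. We equip it with the $L^2$-metric given by the canonical metric of $M$ and the Haar probability measure.

Locally on $C^\circ$, choose a decomposition $V=V_1\oplus V_2$ into Lagrangian subspaces. Put $L_2=L\cap V_2$ and $X=\Hom(L_2,\ZZ)$. The form $E$ identifies $V_1$ with $X\otimes\QQ$, and the projection gives a map $\phi\colon L\to X$ whose image has index $\chi$. The Lie algebra of a fibre is $L_2\otimes\CC$, and a basis of $X$ gives coordinates $z=(z_1,\dots,z_g)$ on it. The periods of $V_1$ define a symmetric form $\tau$ on $X$, and we choose the sign of the identification so that $\Ima\tau>0$. Let us write $\tau[x]=\tau(x,x)$.

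In the classical trivialization, the sections of $M$ are $L_2$-periodic functions of $z$. Translation by $l\in L$ multiplies them by $e^{-\pi i\tau[\phi(l)]-2\pi i\langle\phi(l),z\rangle}$ times a constant of absolute value one. Comparing Fourier coefficients gives the local frame
\begin{equation}\label{eq_theta}
\theta_\xi(z)=\sum_{x\in\xi}\epsilon(x)\,e^{\pi i\tau[x]+2\pi i\langle x,z\rangle},\qquad\xi\in X/\phi(L),
\end{equation}
of $\Ecal$, where the $\epsilon(x)$ have absolute value one and do not depend on $\tau$. The $\theta_\xi$ are orthogonal, and $\|\theta_\xi\|^2=c_0\det(\Ima\tau)^{-1/2}$ for a constant $c_0$. On the other hand, the Gram matrix of $dz_1,\dots,dz_g$ is a constant multiple of $\Ima\tau$. We deduce
\begin{equation}\label{eq_curvE}
\Theta_\Ecal=-\tfrac12\Theta_\omega\cdot\mathrm{id}.
\end{equation}
For a local coordinate $t$ on $C^\circ$, the series \eqref{eq_theta} satisfy the heat equation
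\begin{equation}\label{eq_heat}
4\pi i\,\partial_t\theta_\xi=\sum_{a,b}\tau_{ab}'(t)\,\partial_{z_a}\partial_{z_b}\theta_\xi.
\end{equation}

Near a cusp $t=0$ we will always choose $V_2\supseteq W$. Then $dz_1,\dots,dz_g$ is a frame of $\Omega$ at the cusp, and on sectors of bounded angle we have
\[
\tau(t)=\frac{\log t}{2\pi i}Q+\tau_0(t),\qquad Q[x]=|E(x,Nx)|.
\]
Here $\tau_0$ is holomorphic at $0$ and $\Ima\tau_0(0)$ is positive definite on $\ker Q$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq_CS}
\langle x,w\rangle^2\leq Q[x]\,q(w)\qquad\text{for }x\in X,\ w\in W.
\end{equation}

\begin{lem}\label{lem_tail}
Let $m\geq0$. A subseries of \eqref{eq_theta} in which all terms satisfy $Q[x]\geq2m$ is $O(|t|^m)$, locally uniformly in $z$. The same bound holds for each of its Taylor coefficients at $z=0$.
\end{lem}

\begin{proof}
Choose $t_0>0$ so small that $\frac{-\log t_0}{2\pi}Q+\Ima\tau_0(t)$ is uniformly positive definite for $t$ near $0$. For $|t|\leq t_0$ we have $|t|^{Q[x]/2}\leq(|t|/t_0)^m\,t_0^{Q[x]/2}$. So the subseries is dominated by $(|t|/t_0)^m$ times a fixed convergent Gaussian sum. The last statement follows from Cauchy's estimates.
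\end{proof}

\subsection{Definition of the Wronskian}\label{sec_wronskian}
We will consider a family of commutative groups $G$ over $C^\circ$ together with a vector bundle $\Fcal$ of sections of a rigidified line bundle on $G$. There are two cases.
\begin{enumerate}[label=(\Roman*)]
\item We take $G=A$ and $\Fcal=\Ecal$.
\item Let $P$ be a torsion section of order $n$ and let $k\geq1$. Assume that $E$ is even on the lattice of $A/\langle P\rangle$. Then $\langle P\rangle$ acts on $M$, and it acts unitarily on $\Ecal$. Let us write $\Gm=\CC/n\ZZ$, with coordinates $y$ and $u=e^{-2\pi iy/n}$. Let $\mu\subseteq A\times\Gm$ be the subgroup generated by $(P,\,y=1)$. We take
\[
G=(A\times\Gm)/\mu,\qquad\Fcal=\Big(\bigoplus_{0\leq j<nk}\Ecal\cdot u^j\Big)^{\mu}.
\]
\end{enumerate}
Let $R$ be the rank of $\Fcal$. We have $R=\chi$ in case (I) and $R=k\chi$ in case (II). In both cases $\Fcal$ is a direct sum of orthogonal holomorphic summands of $\Ecal$. With the direct sum metric, it satisfies \eqref{eq_curvE}. The cotangent bundle $\Omega_G$ along the zero section is $\Omega$ or $\Omega\oplus\Ocal\,dy$. With the constant metric on the second summand, it satisfies \eqref{eq_curv}.

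Let $\Fcal^j\subseteq\Fcal$ be the subsheaf of sections vanishing to order at least $j$ along the zero section. It is the kernel of a map of vector bundles on a curve, hence a subbundle. Taking leading terms gives injective maps of sheaves $\Fcal^j/\Fcal^{j+1}\to\Sym^j\Omega_G$. Let $r_j$ be their ranks.

\begin{defin}
The \emph{Wronskian} of $\Fcal$ is the non-zero section
\[
\delta\in H^0\Big(C^\circ,(\det\Fcal)^{-1}\otimes\bigotimes_j{\textstyle\bigwedge}^{r_j}\Sym^j\Omega_G\Big)
\]
given by the product of the top exterior powers of these maps. For a point $c\in C$ with local coordinate $t$, let us put
\[
\ord_c\delta:=\liminf_{t\to0}\frac{\log\|\delta\|}{\log|t|}.
\]
\end{defin}

Suppose that on one fibre all non-zero elements of $\Fcal$ have order at most $J$ at the origin. Then $\Fcal^{J+1}=0$. Given a basis $f_1,\dots,f_R$ of a fibre of $\Fcal$, we form the \emph{Taylor matrix}, whose rows consist of the Taylor coefficients of order at most $J$ of the $f_i$. The coordinates of $\delta(f_1\wedge\dots\wedge f_R)$ are maximal minors of this matrix, namely those with $r_j$ columns of order $j$. Indeed, the matrix is block triangular if the basis is adapted to the filtration, and both sides transform by the determinant under a change of basis.

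The matrix $\Ima\tau$ and its inverse grow at most logarithmically at a cusp, so the metrics do not affect the order. We obtain the following criterion: \emph{if all maximal minors of the Taylor matrix are $O(|t|^a)$, for a frame consisting of constant linear combinations of the $\theta_\xi$ or of the $\theta_\xi u^j$, then $\ord_c\delta\geq a$.}

\begin{prop}\label{prop_global}
We have $\ord_c\delta\geq0$ for all $c\in C$, and
\[
\sum_{c\in C}\ord_c\delta\leq R\,\big(J+\tfrac12\big)\,h.
\]
\end{prop}

\begin{proof}
The first claim is clear on $C^\circ$. At a cusp, Lemma \ref{lem_tail} with $m=0$ shows that the Taylor matrix of an orthonormal basis has entries of size at most $|t|^{-o(1)}$. This proves the first claim.

By \eqref{eq_curv} and \eqref{eq_curvE}, the curvature of the bundle containing $\delta$ is at most $\kappa\,\Theta_\omega\cdot\mathrm{id}$, where $\kappa=R(J+\frac12)$. Let $\eta$ be a non-zero meromorphic section of $\omega$. Then
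\[
\psi=\log\|\delta\|-\kappa\log\|\eta\|
\]
is subharmonic away from the cusps and the divisor of $\eta$, and it is not identically $-\infty$. Take any finite set containing these points, and for each $c$ in it choose a real number $b_c<\ord_c\delta-\kappa\ord_c\eta$. The function $\psi-b_c\log|t|$ is bounded above near $c$, so it extends subharmonically. Hence the Laplacian of $\psi$ on $C$ dominates the measure with mass $2\pi b_c$ at each $c$. Its total mass is zero, so $\sum_cb_c\leq0$. The result follows because $\sum_c\ord_c\eta=h$.
\end{proof}

\section{The zeros of the Wronskian}

In this section we exhibit zeros of the Wronskian and deduce lower bounds for the height. We keep the notation of Section \ref{sec_families} and write $\rho=\rho(A)$.

\subsection{Cusps and fibres with a small subvariety}
For principal polarizations, a more precise form of part (a) below follows from the formula of de Jong--Shokrieh \cite{dJS}. We need a statement which is uniform in the polarization.

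\begin{prop}\label{prop_special}
Suppose that the very general fibre of $A$ is balanced.
\begin{enumerate}
\item Let us choose a non-zero vector $w_c\in L\cap W$ at each cusp $c$. Then
\[
\sum_c\frac{\rho}{q(w_c)}\leq32g^2h.
\]
\item For every finite set of points $c\in C^\circ$ we have
\[
\sum_c\Big(\frac{\rho_{\max}(A_c)}{\rho}-2g^2\Big)\leq8g^2h,\qquad\sum_c\Big(\frac{\rho}{\rho_{\min}(A_c)}-2g^2\Big)\leq8g^2h.
\]
\end{enumerate}
\end{prop}

\begin{proof}
We use case (I) for the polarization $DE$, where $D$ is large and sufficiently divisible. The symbols $\rho$, $q$ and $L^\vee$ continue to refer to $E$. By Corollary \ref{cor_mult}, we can take $J=\lfloor g^2D\rho\rfloor$.

(a) Applying the statement to $A^\vee$ in place of $A$, we see from \eqref{eq_sizes} that it suffices to prove
\begin{equation}\label{eq_dualcusp}
\sum_c\frac1{q(w_c)}\leq32g^2\rho h\qquad\text{for }0\neq w_c\in L^\vee\cap W.
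\end{equation}
The map $x\mapsto\langle x,w_c/D\rangle$ induces a homomorphism $X/\phi(L)\to\RR/\ZZ$. For large $D$ it is non-trivial, because $w_c/D\notin L$. Let $d_\xi$ be the distance from the image of $\xi$ to zero. The quadratic form attached to $DE$ takes the value $q(w_c)/D$ at $w_c/D$. Thus, \eqref{eq_CS} gives $Q[x]\geq Dd_\xi^2/q(w_c)$ for all $x\in\xi$.

The mean of the squared distance to zero over a non-trivial finite subgroup of $\RR/\ZZ$ is at least $2/27>1/16$. By Lemma \ref{lem_tail}, applied to each row of the Taylor matrix, we get
\[
\ord_c\delta\geq\sum_\xi\frac{Dd_\xi^2}{2q(w_c)}\geq\frac{RD}{32\,q(w_c)}.
\]
Inserting this into Proposition \ref{prop_global} and letting $D$ tend to infinity proves \eqref{eq_dualcusp}.

(b) By duality, it is enough to prove the first inequality. Choose $Y\subsetneq A_c$ with $\rho(A_c/Y)=\rho_{\max}(A_c)$. Let $e$ be its codimension and put $m=\lfloor D\rho_{\max}(A_c)/2\rfloor$. The normal bundle of $Y$ is trivial. So vanishing to order $m$ along $Y$ imposes at most
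\[
\binom{m-1+e}{e}h^0(Y,M)\leq m^eh^0(Y,M)\leq R/2
\]
conditions on $H^0(A_c,M)$. After a constant change of the frame \eqref{eq_theta}, at least half of its members vanish to order $m$ at the origin of $A_c$.

Let $\sum_if_i(z)t^i$ be such a member. The heat equation \eqref{eq_heat} shows by induction that $f_i$ has order at least $m-2i$. Hence the corresponding row of the Taylor matrix is $O(|t|^{(m-J)/2})$. The other rows are bounded, and we obtain $\ord_c\delta\geq R(m-J)/4$. This inequality is trivially true if $m<J$. Proposition \ref{prop_global} now gives, in the limit $D\to\infty$,
\[
\sum_c\frac14\Big(\frac{\rho_{\max}(A_c)}2-g^2\rho\Big)\leq g^2\rho h.\qedhere
\]
\end{proof}

\subsection{Torsion points on the vanishing cycles}
The next result is the main step of the paper. At a single cusp, it extends Proposition \ref{prop_special}(a) from lattice vectors to vectors which represent rational torsion points. The constant does not depend on the order of the point.

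\begin{thm}\label{thm_key}
Let $A$ be geometrically simple and let $c$ be a cusp. Let $0\neq v\in W$ be a vector whose class in $V/L$ extends to a torsion section $P$ over $C^\circ$. Then
\[
\frac{\rho}{q(v)}\leq\big(12(g+1)^2\big)^{2g+2}h.
\]
\end{thm}

\begin{proof}
Put $\varepsilon=1/(12(g+1)^2)$ and let $n$ be the order of $P$. The very general fibre of $A$ is simple, hence balanced. If $n<\varepsilon^{-g}$, we apply Proposition \ref{prop_special}(a) to $nv\in L$ and get
\[
\rho/q(v)\leq32g^2n^2h\leq\varepsilon^{-2g-2}h.
\]
So let us assume $n\geq\varepsilon^{-g}$. The claim is invariant under scaling of $E$. We may thus assume that $E$ is even on $L+\ZZ v$ and that $\rho$ is as large as we like. We use case (II) with $k=\lfloor\varepsilon^{g+1}\rho\rfloor$ and prove the following two statements:
\begin{enumerate}[label=(\Alph*)]
\item We can take $J=\lfloor\rho/12\rfloor$.
\item We have $\ord_c\delta\geq Rk^2/(4q(v))$.
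\end{enumerate}

(A) Let $A_b$ be a simple fibre. The group $\mu$ acts freely on $A_b\times\PP^1$, and the quotient $\overline G_b$ is a smooth projective equivariant compactification of $G_b$. The elements of $\Fcal_b$ are sections of the ample line bundle obtained by descending $M\boxtimes\Ocal(nk\cdot\infty)$. For this line bundle we have
\[
\deg\overline G_b=(g+1)!\,\chi k.
\]
Since $A_b$ is simple, the connected algebraic subgroups of $G_b$ other than $G_b$ are $0$, $A_b$ and $\Gm$. Their closures have degrees $1$, $g!\chi$ and $nk$. Using $(g+1)!\leq(g+1)^g$, Proposition \ref{prop_mult} bounds the order of a non-zero section by
\[
(g+1)^2\max\Big\{(\rho^gk)^{1/(g+1)},\ k,\ \rho n^{-1/g}\Big\}\leq(g+1)^2\varepsilon\rho=\rho/12.
\]

(B) Near the cusp we have $v\in V_2$, so $P$ acts in the classical trivialization by $z\mapsto z+v$. The class of $\langle x,v\rangle$ in $\frac1n\ZZ/\ZZ$ depends only on the class $\xi$ of $x$ in $X/\phi(L)$. Hence a frame of $\Fcal$ is given by
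\[
f_{\xi,j}=\theta_\xi(z)\,e^{-2\pi ijy/n},\qquad0\leq j<nk,\quad j/n\equiv\langle\xi,v\rangle\bmod\ZZ.
\]
In the coordinates $z'=z-yv$ and $y$, these functions read
\[
f_{\xi,j}=\sum_{x\in\xi}\epsilon(x)\,e^{\pi i\tau[x]+2\pi i\langle x,z'\rangle}\,e^{2\pi i(\langle x,v\rangle-j/n)y}.
\]
Let us observe that all frequencies $\nu=\langle x,v\rangle-j/n$ are integers.

We split each series into the terms with $|\langle x,v\rangle|<k$ and the remaining terms. This decomposes the Taylor matrix as $S_0+S_1$. By \eqref{eq_CS} and Lemma \ref{lem_tail}, the matrix $S_0$ is bounded and
\[
S_1=O\big(|t|^{k^2/(2q(v))}\big).
\]
The terms contributing to $S_0$ satisfy $-2k<\nu<k$. So the rows of $S_0$ lie in the span of the $J$-jets of the functions $(z')^\alpha e^{2\pi i\nu y}$ with $|\alpha|\leq J$ and $-2k<\nu<k$. For $\rho\geq12$ we have $J+1\leq\rho/6$, and therefore
\[
\operatorname{rank}S_0\leq3k(J+1)^g\leq k\chi/2=R/2.
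\]
Let us expand a maximal minor of $S_0+S_1$ multilinearly in the rows. Every non-zero term contains at least $R/2$ rows of $S_1$. This proves (B).

Now, Proposition \ref{prop_global} gives $k^2/(4q(v))\leq\rho h/6$, that is,
\[
\frac{\rho}{q(v)}\leq\frac23\Big(\frac\rho k\Big)^2h.
\]
As we scale $E$, the quotient $\rho/k$ tends to $\varepsilon^{-g-1}$, and the theorem follows.
\end{proof}

\section{The torsion bounds}

It remains to apply the preceding estimates to suitable lattices. Let $A$ have dimension $g$ and toric rank $r$ at a fixed place. For a finite subgroup $T\cong\bigoplus_{i=1}^{2g}\ZZ/n_i\ZZ$ with $n_1\mid\dots\mid n_{2g}$, let us write
\[
\beta(T):=n_1\cdots n_{2r}.
\]
Clearly $\beta(T)\leq|T|^{r/g}$. A subquotient of $T$ generated by $2g-2r$ elements has order at most $n_{2r+1}\cdots n_{2g}$. In particular, $\beta(T)$ is the smallest index of a subgroup generated by $2g-2r$ elements.

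Toric ranks are additive in an exact sequence $0\to A_1\to A\to A_2\to0$. Put $T_1=T\cap A_1$ and let $T_2$ be the image of $T$ in $A_2$. Lifting generators shows
\begin{equation}\label{eq_submult}
\beta(T)\leq\beta(T_1)\beta(T_2).
\end{equation}

\subsection{The bound in terms of the height}
Let us first keep the notation of Section \ref{sec_families}. A finite group $T$ of torsion sections corresponds to a local system of lattices $L'\supseteq L$ such that monodromy acts trivially on $T=L'/L$. It then also acts trivially on $L^\vee/L'^\vee$. The abelian variety $A'':=(A/T)^\vee$ has lattice $L'^\vee$ and height $h$, and \eqref{eq_sizes} gives
\begin{equation}\label{eq_rhoprod}
\rho(A)\rho(A'')=|T|^{1/g}.
\end{equation}

\begin{lem}\label{lem_lattice}
At a cusp of toric rank $r$, there are non-zero vectors
\begin{enumerate}
\item $w\in L\cap W$ and $w'\in L'^\vee\cap W$ with $q(w)q(w')\leq r^2$,
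\item $v\in L'\cap W$ and $v'\in L^\vee\cap W$ with $q(v)q(v')\leq r^2\beta(T)^{-2/r}$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute covolumes in $(W,q)$. The scalar product of $Nx$ and $w$ is $\pm E(x,w)$. So $L^\vee\cap W$ is the dual lattice of $NL$, and $L'^\vee\cap W$ is the dual lattice of $NL'$. Since $1+N$ acts trivially on $T$, we have $NL'\subseteq L\cap W$. This gives
\[
\covol(L\cap W)\covol(L'^\vee\cap W)=\frac{\covol(L\cap W)}{\covol(NL')}\leq1.
\]
The filtration $W\subseteq W^\perp\subseteq V$ induces a filtration on $T$. Its outer graded pieces have orders $[L'\cap W:L\cap W]$ and $[NL':NL]$, and the middle one is generated by $2g-2r$ elements. Hence the product of these two indices is at least $\beta(T)$, and we deduce
\[
\covol(L'\cap W)\covol(L^\vee\cap W)\leq\beta(T)^{-1}.
\]
By Minkowski's theorem, a lattice $\Lambda\subseteq W$ contains a non-zero vector on which $q$ is at most $r\covol(\Lambda)^{2/r}$. Both claims follow.
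\end{proof}

Let us now return to an arbitrary abelian variety $A$ over $K=\CC(B)$. Let $C\to B$ be the cover with function field $K(A[3])$. It has degree $d\leq3^{4g^2}$ and is unramified at the places of good reduction. Over $C$, the abelian variety is semistable by Raynaud's criterion, and all its endomorphisms, hence all its abelian subvarieties, are defined \cite{silverberg}. The \emph{stable height} $h(A)$ is the height over $C$ divided by $d$.

\begin{thm}\label{thm_height}
If $A/K$ has toric rank $r\geq1$ at some place, then every finite subgroup $T\subseteq A(K)$ satisfies
\[
\beta(T)\leq c(g)\,h(A)^{2r/3}.
\]
\end{thm}

\begin{proof}
Over $C$, there is a filtration of $A$ with geometrically simple quotients, each of height at most $d\,h(A)$. A quotient of toric rank zero contributes the factor $1$ to \eqref{eq_submult}. So it suffices to treat a geometrically simple semistable abelian variety of height $h$.

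Choose $v$ and $v'$ as in Lemma \ref{lem_lattice}(b). They represent torsion sections of $A$ and of $A''$, respectively. Applying Theorem \ref{thm_key} to both abelian varieties and using \eqref{eq_rhoprod}, we obtain
\[
c(g)h^2\geq\frac{\rho(A)}{q(v)}\cdot\frac{\rho(A'')}{q(v')}\geq\frac{|T|^{1/g}\beta(T)^{2/r}}{r^2}\geq\frac{\beta(T)^{3/r}}{r^2}.\qedhere
\]
\end{proof}

\subsection{The bound in terms of the genus}
Let $s$ be the number of places of bad reduction of $A/K$. If $A$ is not isotrivial, the Arakelov inequality of Faltings and Deligne \cite{faltings,deligne} states that
\begin{equation}\label{eq_arakelov}
h(A)\leq\frac g2(2\gamma-2+s).
\end{equation}
The general case follows from the semistable one by passing to $C$, because $2\gamma-2+s$ is multiplied by $d$ if we count all points above the bad places. We now show that $s$ can be absorbed as soon as there is enough torsion.

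\begin{prop}\label{prop_bad}
There is an effective constant $c_1(g)$ with the following property. If $A$ is $K$-simple and not isotrivial, and $A(K)$ contains a finite subgroup $T$ with $|T|\geq c_1(g)$, then $h(A)\leq2g(\gamma-1)$.
\end{prop}

\begin{proof}
Put $\lambda=|T|^{1/(2g)}$. By Lemma \ref{lem_size}(b), Proposition \ref{prop_special} applies to the pullbacks of $A$, $A'=A/T$ and $A''$ to $C$. They all have height $d\,h(A)$. Let us choose one point $c\in C$ above each bad place. Suppose that $s_1$ of these points are cusps and that $s_2$ of them lie in $C^\circ$.

At a cusp, Lemma \ref{lem_lattice}(a) and \eqref{eq_rhoprod} give
\[
\frac{\rho(A)}{q(w)}+\frac{\rho(A'')}{q(w')}\geq2\Big(\frac{\lambda^2}{q(w)q(w')}\Big)^{1/2}\geq\frac{2\lambda}g.
\]
Proposition \ref{prop_special}(a) therefore implies $s_1\lambda\leq32g^3d\,h(A)$.

At a point $c\in C^\circ$, the local monodromy $\sigma\neq1$ at the place below $c$ has finite order. The period map extends over $c$ and is equivariant for the inertia group, so $\sigma$ is an automorphism of the polarized abelian variety $A_c$. Since $\sigma$ acts trivially on $L'/L$, the map $\sigma-1$ defines a non-zero homomorphism $A'_c\to A_c$ of norm at most $2$. Lemma \ref{lem_size}(a) and \eqref{eq_sizes} give
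\[
\frac{\rho(A)}{\rho_{\min}(A_c)}\cdot\frac{\rho_{\max}(A'_c)}{\rho(A')}\geq\frac{\lambda^2}4.
\]
Hence the sum of the two factors is at least $\lambda$, and Proposition \ref{prop_special}(b) implies $s_2(\lambda-4g^2)\leq16g^2d\,h(A)$.

If $\lambda$ is large enough in terms of $g$, we get $s=s_1+s_2\leq h(A)/g$. Then \eqref{eq_arakelov} yields $h(A)\leq g(\gamma-1)+h(A)/2$, as desired.
\end{proof}

\begin{thm}\label{thm_genus}
If $A/K$ has dimension $g$ and toric rank $r$ at some place, then every finite subgroup $T\subseteq A(K)$ satisfies
\[
\beta(T)\leq c(g)(\gamma+1)^{2r/3}.
\]
For $1\leq r\leq g$, the exponent cannot be replaced by a smaller one.
\end{thm}

\begin{proof}
By \eqref{eq_submult}, we may assume that $A$ is $K$-simple. The case $r=0$ is trivial, so let $r\geq1$. Then $A$ is not isotrivial. If $|T|<c_1(g)$, there is nothing to prove. Otherwise, we combine Theorem \ref{thm_height} with Proposition \ref{prop_bad}.

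For the last statement, let $B=X(n)$ with $n\geq3$. Its genus satisfies $\gamma\leq n^3/24$ and tends to infinity with $n$. Let $A$ be the product of $r$ copies of the universal elliptic curve and $g-r$ constant elliptic curves. It has toric rank $r$ at every cusp, and $T=A[n]$ is contained in $A(K)$. We have
\[
\beta(T)=n^{2r}\geq(24\gamma)^{2r/3}.\qedhere
\]
\end{proof}

\begin{rem}
The corollary in the introduction follows at once. For $r=g$ we have $\beta(T)=|T|$, and the bound for all finite subgroups gives the bound for $A(K)_{\mathrm{tors}}$. For $T=A[n]$ and $r\geq1$ we have $\beta(T)=n^{2r}$, so that $n^3\leq c(g)(\gamma+1)$.
\end{rem}

\end{document}
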